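\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\newcommand{\Section}[1]{\setcounter{equation}{0}\section{#1}}
\renewcommand{\theequation}{\thesection.\arabic{equation}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\proof}{\noindent{\bf Proof:}\quad}
\newcommand{\qed}{\hfill{Q.E.D.}\vspace{2mm}}
\newcommand{\tens}{\otimes}
\newcommand{\vtens}{\mathbin{\overline{\otimes}}}
\newcommand{\id}{{\rm id}}
\newcommand{\Mor}{{\rm Mor}}
\newcommand{\Bim}{{\rm Bim}}
\newcommand{\is}[2]{\left(#1\,\middle|\,#2\right)}
\newcommand{\its}[3]{\left(#1\,\middle|\,#2\,\middle|\,#3\right)}
\newcommand{\Del}{\Delta}
\newcommand{\Wtil}{\widetilde{W}}
\newcommand{\Qhat}{\widehat{Q}}
\newcommand{\Ahat}{\widehat{A}}
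\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\sfl}{{\mathsf l}}
\newcommand{\sfr}{{\mathsf r}}
\newcommand{\sfp}{{\mathsf p}}

\begin{document}

\title{Every subfactor comes from\\ a modular multiplicative unitary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-14mm}\begin{abstract}
We show that every unitary tensor category with countably many simple objects
embeds fully into the category of equivariant bimodules over a discrete
quotient of a locally compact quantum group. The quantum group is given by an
explicit modular multiplicative unitary. It is amenable and coamenable,
whatever the category. Consequently the standard invariant of every
irreducible subfactor of finite index is realized by intermediate subfactors
for a minimal action of such a quantum group, and every Jones index is the
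index of a pair of pre-subgroups of a modular multiplicative unitary. We also
show that the theorem fails for quantum groups with trivial scaling group.
\end{abstract}

\Section{Introduction}\label{intro}
Following S. Baaj and G. Skandalis \cite{BS}, one encodes a quantum group in a
unitary $W\in B(H\tens H)$ such that $W_{23}W_{12}=W_{12}W_{13}W_{23}$.
P.M. So\l{}tan and S.L. Woronowicz \cite{SW}, building on \cite{mu}, call
such a multiplicative unitary {\em modular} if there are strictly positive
operators $Q,\Qhat$ on $H$ and a unitary $\Wtil\in B(\overline{H}\tens H)$ with
\begin{gather}
W\bigl(\Qhat\tens Q\bigr)W^*=\Qhat\tens Q,\label{mod1}\\
\its{x\tens u}{W}{z\tens y}
=\its{\overline{z}\tens Qu}{\Wtil}{\overline{x}\tens Q^{-1}y}\label{mod2}
\end{gather}
for $x,z\in H$, $u\in D(Q)$ and $y\in D(Q^{-1})$. By Theorem 2.3 of \cite{SW},
the norm closures $A$ of $\{(\omega\tens\id)W\}$ and $\Ahat$ of
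$\{(\id\tens\omega)W^*\}$ are then $C^*$-algebras. The algebra $A$ carries a
comultiplication $\Del$ with $(\id\tens\Del)W=W_{12}W_{13}$ and a scaling
group $\tau_t={\rm Ad}\,Q^{2it}$. The notion was designed for the quantum
``$az+b$'' and ``$ax+b$'' groups \cite{azb,axb}, and it is still used to
construct deformations of Lie groups \cite{DJM}.

How much of quantum symmetry do these operators describe? The natural test is
the theory of subfactors \cite{Jones}. When $\dim H<\infty$ the answer is
restrictive. The intermediate subfactors of the inclusion defined by $W$
correspond to coideals \cite{ILP} and to {\em pre-subgroups}, that is, lines
$\CC f$ with $W(f\tens f)=f\tens f$. S. Baaj, E. Blanchard and G. Skandalis
\cite{BBS} proved a Lagrange theorem for them: if $f,g$ are unit vectors with
\begin{equation}\label{pre}
W(f\tens f)=f\tens f,\qquad W(g\tens g)=g\tens g,\qquad W(f\tens g)=f\tens g,
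\end{equation}
then the index $|\is{f}{g}|^{-2}$ is an integer. Deformations such as
$SU_q(2)$ reach further. But to capture an arbitrary subfactor, for instance
the Haagerup subfactor \cite{AH}, one has so far had to replace quantum groups
by quantum groupoids \cite{Hayashi,NV,DT}.

The aim of this paper is to show that groupoids are not needed. Every unitary
tensor category, and every irreducible standard invariant, is found inside a
genuine locally compact quantum group in the sense of \cite{KV}. The quantum
group can moreover be taken amenable and coamenable, even if the category is
not amenable. As in the examples of \cite{SW}, the natural operators $Q$ and
$\Qhat$ are different and $Q$ is affiliated with $A$. Here their eigenvalues
are built from the dimensions of simple objects, and it is $Q$ that makes
arbitrary dimensions possible (Proposition \ref{Kac}).

The method is as follows. A groupoid divided by a group of automorphisms that
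acts simply transitively on its objects is a group. The quantum groupoid of a
tensor category usually has no such automorphisms, since its objects have
different dimensions. In Section \ref{enl} we replace it by a restricted
product of infinitely many copies of itself. We arrange the copies so that an
amenable group permuting them is simply transitive on the objects of the
product. In Section \ref{proof} we pass to the quotient.

The groupoid we start from is that of T. Hayashi \cite{Hayashi} and of K. De
Commer and T. Timmermann \cite{DT}. Simply transitive actions were used to
produce quantum groups by S. Vaes and M. Valvekens \cite{VV}, and restricted
products appear in \cite{BSV}. Categories of the kind considered below were
attached to totally disconnected groups in \cite{AV}, and locally compact
quantum groups were reconstructed from such categories in \cite{RV,Rollier}.
The passage to factors in Section \ref{appl} is a version of A. Wassermann's
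invariance principle \cite{Wa}. To our knowledge the enlargement of Section
\ref{enl} and the universality theorem are new.

Let us fix the notation. Scalar products are linear in the second variable,
and $U_{\zeta\eta}$ denotes the matrix element of an operator $U$ on
$V\tens H$ between $\zeta,\eta\in V$. A {\em unitary tensor category} $\cC$ is
a rigid $C^*$-tensor category with simple unit $\one$ and countably many
simple objects. We use the dimension $d$ and the standard solutions
$R_X\colon\one\to\overline{X}\tens X$,
$\overline{R}_X\colon\one\to X\tens\overline{X}$ of the conjugate equations
\cite{LR}. By an {\em algebra} in $\cC$ we mean a connected $C^*$-Frobenius
algebra, that is, an irreducible Q-system \cite{Longo}. The unit $\one$ is an
example. The standard invariant of an irreducible subfactor $N\subset N_1$ of
finite index is the pair consisting of the category generated by the
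$N$-bimodule $N_1$ and the algebra $\Theta=N_1$ in it. The index is
$d(\Theta)$.

\Section{The results}

\begin{Def}\label{bim}
Let $G=(A,\Del)$ be the quantum group of a modular multiplicative unitary. A
discrete group $\Lambda$ is a quotient of $G$ if we are given non-zero
orthogonal projections $p_s\in M(A)$, $s\in\Lambda$, with sum $I$, such that
\[
\Del(p_t)=\sum_{s\in\Lambda}p_s\tens p_{s^{-1}t}.
\]
An equivariant bimodule is a Hilbert space $V=\bigoplus_{k,l\in\Lambda}V(k,l)$
whose rows $V(k,\cdot)$ and columns $V(\cdot,l)$ are finite dimensional,
together with a unitary $U\in M({\mathcal K}(V)\tens A)$ such that
$(\id\tens\Del)U=U_{12}U_{13}$ and
\begin{equation}\label{supp}
U_{\zeta\eta}=p_{k^{-1}k'}\,U_{\zeta\eta}\,p_{l^{-1}l'}
\qquad\mbox{for }\zeta\in V(k,l),\ \eta\in V(k',l').
\end{equation}
\end{Def}

The grading makes $V$ a bimodule over $c_0(\Lambda)$, and \eqref{supp} says
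that both module structures are $G$-equivariant. Equivariant bimodules form a
$C^*$-tensor category $\Bim(G,\Lambda)$. Its morphisms are the intertwiners
that preserve the grading. The tensor product of $V$ and $V'$ has components
$\bigoplus_jV(k,j)\tens V'(j,l)$ and matrix elements
$U_{\zeta\eta}U'_{\zeta'\eta'}$. The unit is $\ell^2(\Lambda)$ with diagonal
grading and matrix elements $p_{k^{-1}k'}$. If $G$ is a group and
$\Lambda=G/K$ with $K$ compact and open, the objects supported on the diagonal
are the representations of $K$.

Our main result is the following.

\begin{Thm}\label{main}
Let $\cC$ be a unitary tensor category and let $\Theta$ be an algebra in
$\cC$. There exist a multiplicative unitary $W$ on a separable Hilbert space
and a countable locally solvable group $\Lambda$ with the following
properties.
\begin{enumerate}
\item\label{s1} $W$ is modular and $\Lambda$ is a quotient of its quantum
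group $G=(A,\Del)$. One can take $Q=\sum_sd(s)^{-1/2}p_s$, where $d$ is a
positive character of $\Lambda$.

\item\label{s2} $G$ is a unimodular locally compact quantum group.

\item\label{s3} $G$ is coamenable and amenable: the counits of $A$ and
$\Ahat$ are bounded. The algebra $A$ is nuclear.

\item\label{s4} There is a fully faithful unitary tensor functor
$\cC\to\Bim(G,\Lambda)$.

\item\label{s5} The image of $\Theta$, with its multiplication, is a right
coideal $*$-subalgebra of $A$ containing all $p_s$.

\item\label{s6} There are unit vectors $f,g$ satisfying \eqref{pre} with
$|\is{f}{g}|^{-2}=d(\Theta)$.
\end{enumerate}
\end{Thm}

The next two statements are proved in Section \ref{appl}.

\begin{Cor}\label{sub}
For every irreducible subfactor of finite index there are an amenable and
coamenable locally compact quantum group $G$, an action of $G$ on a factor $P$
with $(P^G)'\cap P=\CC I$, and factors
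\[
P^G\subset N\subset N_1\subset P
\]
such that $N\subset N_1$ has the standard invariant of the given subfactor.
\end{Cor}

\begin{Prop}\label{Kac}
Let $\Lambda$ be a quotient of a locally compact quantum group $G$ with
trivial scaling group. Then $d(V)^2$ is an integer for every simple object $V$
of $\Bim(G,\Lambda)$.
\end{Prop}

\Section{The enlarged quantum groupoid}\label{enl}
The category $\cC$ and the right $\Theta$-modules in $\cC$ are parts of a
rigid $C^*$-2-category, which we assume to be strict. Let $S$ be a set of
representatives of the simple modules. It is countable. For one of them, say
$m$, we have $\Theta=m\tens\overline{m}$ and $d(\Theta)=d(m)^2$. The
multiplication of $\Theta$ is $\mu=1_m\tens R_m^*\tens1_{\overline{m}}$ and its
unit is $\iota=\overline{R}_m$.

For $X\in\cC$ and $k,l\in S$ consider the Hilbert space
\[
V^X(k,l)=\Mor(k,X\tens l),\qquad\is{\xi}{\eta}1_k=\xi^*\eta,
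\]
and put $V^X=\bigoplus_{k,l}V^X(k,l)$. For $\xi\in V^X(k,l)$ we write
\[
\sfl(\xi)=k,\qquad\sfr(\xi)=l,\qquad w(\xi)=\bigl(d(k)/d(l)\bigr)^{1/2}.
\]
The letters $\xi,\eta,\zeta,\theta$ will stand for such homogeneous vectors,
and sums over them run over homogeneous orthonormal bases. Since
\[
\sum_k\dim V^X(k,l)\,d(k)=d(X)d(l),\qquad
\sum_l\dim V^X(k,l)\,d(l)=d(X)d(k),
\]
every row and column of $V^X$ has dimension at most $d(X)^2$.

A morphism $T\colon X\to Y$ acts by $T\xi=(T\tens1)\xi$. For $\xi\in V^X$ and
$\xi'\in V^Y$ put $\xi\xi'=(1_X\tens\xi')\xi\in V^{X\tens Y}$ if
$\sfr(\xi)=\sfl(\xi')$, and $\xi\xi'=0$ otherwise. The non-zero products of
basis vectors form an orthonormal basis of $V^{X\tens Y}$. Frobenius
reciprocity gives antiunitaries
\[
V^X(k,l)\ni\xi\longmapsto\overline{\xi}
=w(\xi)^{-1}(1_{\overline{X}}\tens\xi^*)(R_X\tens1_l)\in V^{\overline{X}}(l,k),
\]
with $\overline{\overline{\xi}}=\xi$,
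$\overline{\xi\xi'}=\overline{\xi'}\,\overline{\xi}$ and
\begin{equation}\label{cups}
R_X1_l=\sum_{\sfr(\xi)=l}w(\xi)\,\overline{\xi}\xi,\qquad
\overline{R}_X1_k=\sum_{\sfl(\xi)=k}w(\xi)^{-1}\xi\overline{\xi}.
\end{equation}

We recall the algebra of \cite{Hayashi,DT}. Let $\cP$ be the algebraic direct
sum of the spaces $\overline{V^\alpha(k,l)}\tens V^\alpha(k',l')$, where
$\alpha$ runs over representatives of the simple objects of $\cC$. We write
its elementary tensors as $t(\xi,\eta)$. For an arbitrary $X$ choose
isometries $T_i\colon\alpha_i\to X$ with $\sum T_iT_i^*=1$ and put
$t(\xi,\eta)=\sum_it(T_i^*\xi,T_i^*\eta)$. Then
\begin{equation}\label{nat}
t(\xi,T\eta)=t(T^*\xi,\eta)
\end{equation}
for every morphism $T$, and $\cP$ is a $*$-algebra under
\begin{equation}\label{ops}
t(\xi,\eta)t(\xi',\eta')=t(\xi\xi',\eta\eta'),\qquad
t(\xi,\eta)^*=\frac{w(\xi)}{w(\eta)}\,t(\overline{\xi},\overline{\eta}).
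\end{equation}
The elements $p_{k,k'}=t(1_k,1_{k'})$ are orthogonal projections, and their
finite sums are local units. Let $\phi$ be the functional with
$\phi(p_{k,k'})=1$ that vanishes on the summands with $\alpha\neq\one$.

\begin{Lem}\label{P}
For vectors in $V^X$ we have
\begin{equation}\label{unit}
\begin{split}
\sum_{\sfr(\xi)=l}t(\xi,\eta)^*t(\xi,\eta')&=\is{\eta}{\eta'}p_{l,\sfr(\eta)},\\
\sum_{\sfl(\eta)=k}t(\xi,\eta)t(\xi',\eta)^*&=\is{\xi}{\xi'}p_{\sfl(\xi),k}.
\end{split}
\end{equation}
If $\alpha,\beta$ are simple, $\xi,\eta\in V^\alpha$ and
$\xi',\eta'\in V^\beta$, then
\begin{equation}\label{orth}
\phi\bigl(t(\xi,\eta)^*t(\xi',\eta')\bigr)
=\delta_{\alpha\beta}\,\frac{w(\xi)^2}{d(\alpha)}\is{\xi'}{\xi}\is{\eta}{\eta'}.
\end{equation}
Moreover $\cP$ is a directed union of finite dimensional $C^*$-algebras.
\end{Lem}

\proof
By \eqref{cups} we have
$R_X^*(\overline{\eta}\eta')=w(\eta)\is{\eta}{\eta'}1_{\sfr(\eta)}$. By
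\eqref{cups}, \eqref{ops} and \eqref{nat}, the first sum in \eqref{unit} equals
\[
w(\eta)^{-1}t(R_X1_l,\overline{\eta}\eta')
=w(\eta)^{-1}t\bigl(1_l,R_X^*(\overline{\eta}\eta')\bigr)
=\is{\eta}{\eta'}p_{l,\sfr(\eta)}.
\]
The second sum is computed in the same way with $\overline{R}_X$. The object
$\overline{\alpha}\tens\beta$ contains $\one$ only if $\alpha=\beta$, and then
once, through the isometry $d(\alpha)^{-1/2}R_\alpha$. This gives
\eqref{orth}. In particular $\phi$ is positive and faithful.

If $V^\alpha(k,l)\neq0$, then $\alpha$ is contained in $k\tens\overline{l}$.
So for fixed $k,l$ only finitely many $\alpha$ occur, and the corner of $\cP$
cut by a finite sum of the $p_{k,k'}$ is finite dimensional. Having a faithful
positive functional, it is a $C^*$-algebra.
\qed

The projections $p_{k,k'}$ show that $\cP$ describes a quantum groupoid whose
set of objects is $S$. The next lemma supplies the symmetry that will reduce
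the number of objects to one. For a function $b\colon\Omega\to S$ let $J(b)$
be the set of functions $\Omega\to S$ that differ from $b$ at finitely many
points.

\begin{Lem}\label{hotel}
There are a countable set $\Omega$ with a point $\omega_0$, a function
$b\colon\Omega\to S$ with $b(\omega_0)=m$, and a countable locally solvable
group $\Lambda$ acting on $\Omega$, such that $\Lambda$ preserves $J(b)$ and
acts simply transitively on it.
\end{Lem}

\proof
Call a triple $(\Omega,b,\Lambda)$ free if $\Lambda$ is a countable solvable
group acting on the countable set $\Omega$, preserving $J(b)$ and acting
freely on $J(b)$. The triple with $\Omega=\{\omega_0\}$, $b(\omega_0)=m$ and
trivial $\Lambda$ is free.

Let a free triple be given and let $x,y\in J(b)$ lie in different orbits. We
enlarge the triple so that the two orbits merge. Put $\Omega'=\Omega\times\ZZ$.
A function on $\Omega'$ is a sequence $(z_j)_{j\in\ZZ}$ of functions on
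$\Omega$. For $z\in J(b)$ let
\[
z'=(\ldots,x,x,z,y,y,\ldots),
\]
with $z$ in position $0$. Then $J(b')$ consists of the sequences in $J(b)$
that equal $x$ far to the left and $y$ far to the right. The solvable group
\[
\Lambda'=\Bigl(\bigoplus_{j\in\ZZ}\Lambda\Bigr)\rtimes\ZZ
\]
acts on $\Omega'$ and preserves $J(b')$.

This action is free. Indeed, suppose that an element with components $(g_j)$
and $n\in\ZZ$ fixes $(z_j)$, so that $z_j=g_jz_{j-n}$ for all $j$. Then the
sequence of orbits $(\Lambda z_j)$ has period $n$. It equals $\Lambda x$ far to
the left and $\Lambda y\neq\Lambda x$ far to the right, so $n=0$. Hence
$g_jz_j=z_j$ and all $g_j$ are trivial.

We identify $\Omega$ with $\Omega\times\{0\}$ and $\Lambda$ with the summand
$j=0$, which fixes $\Omega'\setminus\Omega$ pointwise. The map $z\mapsto z'$ is
$\Lambda$-equivariant, and $x'$ and $y'$ differ by a shift. So they lie in one
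$\Lambda'$-orbit.

Repeating this step gives free triples $(\Omega_n,b_n,\Lambda_n)$ with
$J(b_n)\subset J(b_{n+1})$. All $J(b_n)$ are countable. By a diagonal
enumeration we can therefore arrange that every element of every $J(b_n)$ lies
in the orbit of the base point at some later stage. Let $\Omega$, $b$ and
$\Lambda$ be the unions of the $\Omega_n$, $b_n$ and $\Lambda_n$. Then $J(b)$
is the union of the $J(b_n)$, and $\Lambda$ acts on it freely and transitively.
\qed

Fix $\Omega,b,\Lambda$ as in the lemma and write $J=J(b)$. A {\em family} is a
collection $X=(X_\omega)_{\omega\in\Omega}$ of objects of $\cC$, almost all
equal to $\one$. It is {\em simple} if all $X_\omega$ are among our simple
representatives. For $k,l\in J$ put
\[
V^X(k,l)=\bigotimes_\omega V^{X_\omega}(k_\omega,l_\omega),\qquad
d(X)=\prod_\omega d(X_\omega),\qquad
d(k)=\prod_\omega\frac{d(k_\omega)}{d(b_\omega)}.
\]
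Almost all factors in these products are trivial. If $V^X(k,l)\neq0$, then $k$
and $l$ agree wherever $X_\omega=\one$, so rows and columns are again finite
dimensional. We regard an object of $\cC$ as a family concentrated at
$\omega_0$.

Let $\cB$ be the restricted tensor product of copies of $\cP$, spanned by the
tensors $\bigotimes_\omega x_\omega$ with $x_\omega=p_{b_\omega,b_\omega}$ for
almost all $\omega$. Equivalently,
\[
\cB=\bigoplus_{\alpha}\ \bigoplus_{k,l,k',l'\in J}
\overline{V^\alpha(k,l)}\tens V^\alpha(k',l'),
\]
where $\alpha$ runs over the simple families. We define products of vectors,
$\overline{\xi}$, $w(\xi)$, $t(\xi,\eta)$ and $\phi$ factor by factor. Then
$w(\xi)^2=d(\sfl(\xi))/d(\sfr(\xi))$ as before, and formulae
\eqref{nat}--\eqref{orth} hold in $\cB$, with $J$ in place of $S$ and families
in place of objects. The algebra $\cB$ is again a directed union of finite
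dimensional $C^*$-algebras. Hence it has a unique $C^*$-completion $B$. This
is an AF algebra, and the GNS representation of $\phi$ is faithful on it.

Permuting the tensor factors, an element $g\in\Lambda$ gives unitaries
$V^X(k,l)\to V^{gX}(gk,gl)$. They preserve products, conjugation and $w$. So
$\Lambda$ acts on $\cB$ by the automorphisms $t(\xi,\eta)\mapsto t(g\xi,g\eta)$,
and these preserve $\phi$.

From now on we identify $J$ with $\Lambda$ through $g\mapsto gb$, so that $b$
becomes the neutral element $e$. Since $d(gk)/d(gl)=d(k)/d(l)$ and $d(e)=1$,
the function $d$ is a positive character of $\Lambda$.

\Section{Proof of Theorem \ref{main}}\label{proof}
Let $v_g$ be the canonical unitary multipliers of the algebraic crossed
product $\cB\rtimes\Lambda$, so that $v_gt(\xi,\eta)v_g^*=t(g\xi,g\eta)$. Define
\begin{equation}\label{u}
u(\xi,\eta)=v_{\sfl(\xi)}^*\,t(\xi,\eta)\,v_{\sfr(\xi)},\qquad p_s=p_{e,s},
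\qquad\sfp=\sum_sp_s.
\end{equation}
The span $\cA$ of the $u(\xi,\eta)$ is the corner
$\sfp(\cB\rtimes\Lambda)\sfp$. The following relations are immediate from
\eqref{ops}:
\begin{align}
u(g\xi,g\eta)&=u(\xi,\eta),\qquad u(1_k,1_{k'})=p_{k^{-1}k'},\label{u1}\\
u(\xi,\eta)&=p_{\sfl(\xi)^{-1}\sfl(\eta)}\,u(\xi,\eta)\,
p_{\sfr(\xi)^{-1}\sfr(\eta)},\label{u2}\\
u(\xi,\eta)u(\xi',\eta')&=u(\xi\xi',\eta\eta')
\qquad\mbox{if }\sfr(\xi)=\sfl(\xi'),\label{u3}\\
u(\xi,\eta)^*&=\frac{w(\xi)}{w(\eta)}\,u(\overline{\xi},\overline{\eta}).
\label{u4}
\end{align}
The map $t(\xi,\eta)\mapsto u(\xi,\eta)$ is a bijection onto $\cA$ from the
part of $\cB$ where $\sfl(\xi)=e$. By \eqref{u1} and simple transitivity, the
same holds for the part where $\sfl(\eta)=e$.

By \eqref{unit} and \eqref{u2},
\begin{equation}\label{uunit}
\begin{split}
\sum_{\sfr(\xi)=l}u(\xi,\eta)^*u(\xi,\eta')
&=\is{\eta}{\eta'}p_{l^{-1}\sfr(\eta)},\\
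\sum_{\sfl(\eta)=k}u(\xi,\eta)u(\xi',\eta)^*
&=\is{\xi}{\xi'}p_{\sfl(\xi)^{-1}k}.
\end{split}
\end{equation}
Summing over $l$ and $k$, we see that the matrix
$U^X=\bigl(u(\xi,\eta)\bigr)_{\xi,\eta\in V^X}$ is unitary. All sums involved
become finite after multiplication by any $p_s$.

Let $\psi$ be the composition of $\phi$ with the canonical expectation
$\cB\rtimes\Lambda\to\cB$, and let $h$ be its restriction to $\cA$. Then $h$ is
positive and faithful, $h(p_s)=1$, and $h(u(\xi,\eta))=0$ if $\xi,\eta$ belong
to a non-trivial simple family.

\begin{Prop}\label{hopf}
The formula
\begin{equation}\label{Del}
\Del\bigl(u(\xi,\eta)\bigr)=\sum_\zeta u(\xi,\zeta)\tens u(\zeta,\eta)
\end{equation}
makes $\cA$ a multiplier Hopf $*$-algebra in the sense of \cite{VD}. The
functional $h$ is left and right invariant, and the counit is
$\epsilon(u(\xi,\eta))=\is{\xi}{\eta}$.
\end{Prop}

\proof
Take \eqref{Del} as the definition for simple families and $\sfl(\xi)=e$. It
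then holds for all $\xi$ by \eqref{u1}, and for all families by \eqref{nat}.
By \eqref{u2} the sum becomes finite after multiplication by $p_s\tens I$ or
$I\tens p_s$ on either side, because this confines $\zeta$ to one row or one
column. So it defines a multiplier of $\cA\tens\cA$, and $\Del(a)(I\tens a')$
and $(a\tens I)\Del(a')$ belong to $\cA\tens\cA$. Coassociativity is clear.
Since $\Del(p_t)=\sum_sp_s\tens p_{s^{-1}t}$, the map $\Del$ is nondegenerate.
By \eqref{u4} it preserves the involution.

To check multiplicativity on $u(\xi,\eta)$ and $u(\xi',\eta')$ we may assume,
by \eqref{u1}, that $\sfr(\xi)=\sfl(\xi')$. Then
$u(\xi,\zeta)u(\xi',\zeta')=u(\xi\xi',\zeta\zeta')$, which vanishes unless
$\sfr(\zeta)=\sfl(\zeta')$. For the remaining pairs \eqref{u3} applies to the
second leg as well. Thus
\[
\Del\bigl(u(\xi,\eta)\bigr)\Del\bigl(u(\xi',\eta')\bigr)
=\sum_{\sfr(\zeta)=\sfl(\zeta')}
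u(\xi\xi',\zeta\zeta')\tens u(\zeta\zeta',\eta\eta')
=\Del\bigl(u(\xi\xi',\eta\eta')\bigr).
\]

Fix a simple family $\alpha$ and $\xi\in V^\alpha(e,\cdot)$. On the span of the
elements $u(\xi,\eta)\tens a'$, the map $a\tens a'\mapsto\Del(a)(I\tens a')$ is
multiplication by the unitary matrix $U^\alpha$. Its inverse there is
\[
u(\xi,\eta)\tens a'\longmapsto\sum_\zeta u(\xi,\zeta)\tens u(\eta,\zeta)^*a'.
\]
Hence this map is a bijection of $\cA\tens\cA$. Fixing
$\eta\in V^\alpha(e,\cdot)$ instead, we find in the same way that
$a\tens a'\mapsto(a\tens I)\Del(a')$ is a bijection. So $(\cA,\Del)$ is a
multiplier Hopf $*$-algebra, and the formula for $\epsilon$ follows from
\eqref{Del}.

Finally, both $(\id\tens h)\Del$ and $(h\tens\id)\Del$ vanish on the
coefficients of non-trivial simple families, and both send $p_t$ to
$\sum_sp_s=I$. This proves invariance.
\qed

Let $H$ be the completion of $\cA$ for the scalar product $h(a^*a')$. It is
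separable.

\begin{Lem}\label{norm}
Left multiplication on $H$ extends to a faithful representation of the
$C^*$-algebra $\sfp(B\rtimes\Lambda)\sfp$.
\end{Lem}

\proof
The GNS representation of $\psi$ is the regular representation induced from
the GNS representation of $\phi$. Since $\Lambda$ is amenable, it is faithful
on the full crossed product $B\rtimes\Lambda$ (\cite{BO}, Theorem 4.2.6). The
range of $\sfp$ in this representation is the orthogonal sum of the closures
of the spaces $\cA v_g$, $g\in\Lambda$. Since $\psi$ is invariant under
${\rm Ad}\,v_g$, the map $a\mapsto av_g$ identifies each of them with $H$ as a
left $\cA$-module.
\qed

By \eqref{orth} we have $H=\bigoplus_\alpha K_\alpha\tens V^\alpha$, where
$K_\alpha$ is the space $\overline{V^\alpha(e,\cdot)}$ with its scalar product
multiplied by $w^2/d(\alpha)$. Define
\begin{equation}\label{W}
W(a\tens a')=\Del(a)(I\tens a'),\qquad\mbox{that is,}\qquad
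W=\bigoplus_\alpha I_{K_\alpha}\tens U^\alpha.
\end{equation}
This operator is unitary by \eqref{uunit}, and multiplicative because $\Del$ is
coassociative. Its slices by the vector functionals coming from $\cA$ span
$\cA$. Therefore $A=\sfp(B\rtimes\Lambda)\sfp$.

\vspace{2mm}
{\bf Ad \ref{s1}.} Define strictly positive operators on $H$, with core $\cA$,
by
\begin{equation}\label{Q}
Qa=d(s)^{-1/2}a\quad\mbox{for }a\in p_s\cA,\qquad
\Qhat\,u(\xi,\eta)=w(\eta)^{-1}u(\xi,\eta).
\end{equation}
By \eqref{u2}, the operator $u(\zeta,\eta)$ maps $p_sH$ into $p_{s'}H$, where
$s=\sfr(\zeta)^{-1}\sfr(\eta)$ and $s'=\sfl(\zeta)^{-1}\sfl(\eta)$, and it
vanishes on the complement of $p_sH$. Since $d$ is a character,
\begin{equation}\label{ratio}
\bigl(d(s')/d(s)\bigr)^{1/2}=w(\eta)/w(\zeta).
\end{equation}
In other words $w(\zeta)^{-1}d(s')^{-1/2}=w(\eta)^{-1}d(s)^{-1/2}$. So $W$
preserves every eigenspace of $\Qhat\tens Q$, which is \eqref{mod1}.

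By \eqref{ratio} and \eqref{u4},
\[
Q^{-1}u(\zeta,\eta)Q=\frac{w(\eta)}{w(\zeta)}\,u(\zeta,\eta)
=u(\overline{\zeta},\overline{\eta})^*
=\bigl(U^{\overline{\alpha}\,*}\bigr)_{\overline{\eta}\,\overline{\zeta}}
\]
for $\zeta,\eta\in V^\alpha$. Identify the complex conjugate of $V^\alpha$ with
$V^{\overline{\alpha}}$ through $\zeta\mapsto\overline{\zeta}$ and put
\[
\Wtil=\bigoplus_\alpha I_{\overline{K_\alpha}}\tens U^{\overline{\alpha}\,*}.
\]
This is a unitary, and \eqref{mod2} holds for vectors in $\cA$. It extends to
all admissible vectors because $\cA$ is a core for $Q$ and $Q^{-1}$. Thus $W$
is modular. By \eqref{Del} and \eqref{W}, the comultiplication provided by
\cite{SW} extends $\Del$. The projections $p_s$ make $\Lambda$ a quotient of
$G$.

\vspace{2mm}
{\bf Ad \ref{s2}.} A multiplier Hopf $*$-algebra with a positive invariant
functional completes, in its GNS representation, to a locally compact quantum
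group whose Haar weight extends that functional \cite{KVD,KV}. We apply this to
Proposition \ref{hopf}. Since $h$ is invariant on both sides, $G$ is
unimodular.

\vspace{2mm}
{\bf Ad \ref{s3}.} The algebra $A$ is nuclear, being a corner in the crossed
product of an AF algebra by an amenable group.

Let $\pi(t(\xi,\eta))$ be the operator on $\ell^2(\Lambda)$ equal to
$\is{\xi}{\eta}$ times the matrix unit with indices $\sfl(\xi),\sfr(\xi)$. By
\eqref{ops}, $\pi$ is a $*$-representation of $\cB$, so it extends to $B$.
Together with the left translations it gives a representation of
$B\rtimes\Lambda$. This sends $u(\xi,\eta)$ to $\is{\xi}{\eta}$ times the
projection onto the basis vector $e$. Hence $|\epsilon(a)|\leq\|a\|$ for
$a\in\cA$, by Lemma \ref{norm}.

The $p_s$ span a copy of $\ell^2(\Lambda)$ in $H$, and
$W(p_t\tens a)=p_{ts^{-1}}\tens a$ for $a\in p_sH$. Let $x_n\in\ell^2(\Lambda)$
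be unit vectors that are asymptotically invariant under right translations.
Then $W(x_n\tens a)-x_n\tens a\to0$ for all $a\in H$. So
$\its{x_n}{(\id\tens\omega)W^*}{x_n}\to\omega(I)$ for all $\omega\in B(H)_*$,
and the counit of $\Ahat$ is bounded.

\vspace{2mm}
{\bf Ad \ref{s4}.} By \eqref{u2}, \eqref{uunit} and \eqref{Del}, each pair
$(V^X,U^X)$ is an equivariant bimodule. Morphisms of $\cC$ act as intertwiners
by \eqref{nat}. The unitaries $\xi\tens\xi'\mapsto\xi\xi'$ are natural and
associative, and they are intertwiners by \eqref{u3}. We obtain a unitary
tensor functor $X\mapsto(V^X,U^X)$.

Let $\alpha,\beta$ be simple and let $T\colon V^\alpha\to V^\beta$ be a
morphism of $\Bim(G,\Lambda)$. The intertwining relation reads
$u(T^*\zeta,\eta)=u(\zeta,T\eta)$ for $\zeta\in V^\beta$ and
$\eta\in V^\alpha$. Since $T$ preserves the grading, the same unitaries $v_g$
appear on both sides in \eqref{u}. Cancelling them we get
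\[
t(T^*\zeta,\eta)=t(\zeta,T\eta)\quad\mbox{in }\cB.
\]
The two sides lie in the summands labelled by $\alpha$ and $\beta$. Hence
$T=0$ if $\alpha\neq\beta$, and $T$ is a scalar if $\alpha=\beta$. The spaces
$V^\alpha$ are non-zero, so the functor is fully faithful.

\vspace{2mm}
{\bf Ad \ref{s5}.} Recall that $b(\omega_0)=m$. So
$V^X(e,e)=\Mor(m,X\tens m)$ for $X\in\cC$. Put
$\xi_0=1_m\tens R_m\in V^\Theta(e,e)$. The conjugate equations give
\begin{equation}\label{xi0}
\xi_0\xi_0=\mu^*\xi_0,\qquad\iota^*\xi_0=1_e,\qquad
\mu(\zeta\xi_0)=\is{\xi_0}{\zeta}\xi_0\quad(\zeta\in V^\Theta).
\end{equation}
Define $j(\eta)=u(\xi_0,\eta)$ for $\eta\in V^\Theta$, and let $\cA_1$ be the
span of these elements. By \eqref{nat}, \eqref{u3}, \eqref{xi0} and
\eqref{Del},
\begin{equation}\label{j}
j(\eta)j(\eta')=j\bigl(\mu(\eta\eta')\bigr),\qquad j(\iota1_s)=p_s,\qquad
\Del\bigl(j(\eta)\bigr)=\sum_\zeta j(\zeta)\tens u(\zeta,\eta).
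\end{equation}
By Frobenius reciprocity every $\xi\in V^X(e,e)$, $X\in\cC$, equals $T\xi_0$
for some $T\colon\Theta\to X$. Hence $\cA_1$ contains $u(\xi,\eta)$ for all such
$\xi$, and by \eqref{u4} it is closed under the involution.

Choose isometries $T_i\colon\alpha_i\to\Theta$ with simple $\alpha_i$ and
$\sum T_iT_i^*=1$. For $T\in\Mor(\Theta,\Theta)$ the number
$\is{\xi_0}{T\xi_0}$ is the categorical trace of $T$ divided by $d(m)$. So
$\is{T_i^*\xi_0}{T_{i'}^*\xi_0}=\delta_{ii'}d(\alpha_i)/d(m)$ whenever
$\alpha_i=\alpha_{i'}$. Now \eqref{orth} gives
\begin{equation}\label{iso}
h\bigl(j(\eta)^*j(\eta')\bigr)=d(m)^{-1}\is{\eta}{\eta'}.
\end{equation}
Thus $j$ is a multiple of an isometry. By \eqref{j} it identifies the image of
$\Theta$, as an algebra and as an equivariant bimodule, with the right coideal
$\cA_1$.

\vspace{2mm}
{\bf Ad \ref{s6}.} Put $f=p_e=j(\iota1_e)$ and $g=j(\xi_0)$. Since
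$\|\iota1_e\|^2=\|\xi_0\|^2=d(m)$, formula \eqref{iso} shows that these are
unit vectors and that
\[
\is{f}{g}=d(m)^{-1}\is{\iota1_e}{\xi_0}=d(m)^{-1}.
\]
For $a\in p_e\cA$ we have $W(p_e\tens a)=p_e\tens a$. This covers $a=f$ and
$a=g$.

If $\sfr(\zeta)=e$, then \eqref{u3}, \eqref{xi0} and \eqref{nat} give
\[
u(\zeta,\xi_0)g=u(\zeta\xi_0,\mu^*\xi_0)
=u\bigl(\mu(\zeta\xi_0),\xi_0\bigr)=\is{\zeta}{\xi_0}g.
\]
If $\sfr(\zeta)\neq e$, both $u(\zeta,\xi_0)g$ and $\is{\zeta}{\xi_0}$ vanish.
Therefore
\[
W(g\tens g)=\sum_\zeta j(\zeta)\tens u(\zeta,\xi_0)g=g\tens g.
\]
Since $d(m)^2=d(\Theta)$, the proof is complete.
\qed

\Section{Applications}\label{appl}
{\bf Proof of Corollary \ref{sub}.} Apply Theorem \ref{main} to the standard
invariant $(\cC,\Theta)$ of the given subfactor. Put $M=A''$, $D_1=\cA_1''$ and
$D=\{p_s\}''=\ell^\infty(\Lambda)$.

Every locally compact quantum group has a strictly outer action on a factor
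\cite{Vaes2}. Apply this to the quantum group whose crossed products carry a
dual action of $G$, and let $P$ be the crossed product. By \cite{Vaes1},
Section 2, we obtain a factor $P\supset M$ and an action
$\gamma\colon P\to M\vtens P$ such that $\gamma|_M=\Del$,
$(P^G)'\cap P=\CC I$ and
\begin{equation}\label{cot}
\gamma(P)=\{z\in M\vtens P:(\Del\tens\id)z=(\id\tens\gamma)z\}.
\end{equation}
Let $N=\gamma^{-1}(D\vtens P)$ and $N_1=\gamma^{-1}(D_1\vtens P)$. These
algebras contain $P^G$, so they are factors. We identify $N$ with $\gamma(N)$.

For $X\in\cC$ let $E_X$ be the space of bounded operators
$\ell^2(\Lambda)\to V^X$ that map each $1_l$ into the column $V^X(\cdot,l)$.
Then $E_\one=D$, and $E_X$ is a correspondence over $D$. Its scalar product is
$x^*x'$, and the left action $\lambda$ of $D$ is given by the row grading. The
formula $\delta_X(x)=U^X(x\tens I)U^{\one*}$ defines a coaction
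$E_X\to E_X\vtens M$. On homogeneous vectors it is
$\eta\mapsto\sum_\zeta\zeta\tens u(\zeta,\eta)$, and by \eqref{uunit} it is
compatible with $\lambda$ and with the scalar product. Put
\[
F(X)=\{y\in E_X\vtens P:(\delta_X\tens\id)y=(\id\tens\gamma)y\}.
\]
By \eqref{cot} we have $F(\one)=N$, so $F(X)$ is a correspondence over $N$.

The columns of $V^X$ have bounded dimension. Hence there is a finite frame,
that is, elements $x_1,\ldots,x_n\in E_X$ with $\sum x_ix_i^*=I$. Since
$\gamma|_M=\Del$, the elements $y_i=\delta_X(x_i)$ belong to $F(X)$, and
$\sum y_iy_i^*=I$. The product of vectors gives an isometry
\[
F(X)\tens_NF(Y)\longrightarrow F(X\tens Y).
\]
It is onto, because the products of two frames form a frame. So $F$ is a
unitary tensor functor.

We claim that $F$ is fully faithful. A bimodule map $\Phi\colon F(X)\to F(Y)$
is left multiplication by the operator
$T=\sum\Phi(y_i)y_i^*\in B(V^X,V^Y)\vtens P$. This operator preserves columns,
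intertwines the left actions of $N$, and satisfies
\[
U^Y_{12}T_{13}U^{X*}_{12}=(\id\tens\gamma)T.
\]
As $I\tens P^G\subset N$ and $(P^G)'\cap P=\CC I$, we have $T=T_0\tens I$. Thus
$T_0$ intertwines $U^X$ and $U^Y$. As $N$ contains
$\Del(p_t)=\sum_sp_s\tens p_{s^{-1}t}$, the operator $T_0$ also preserves rows.
By Statement \ref{s4} of Theorem \ref{main} it comes from a unique morphism of
$\cC$, and the claim follows.

It remains to identify $F(\Theta)$ with $N_1$. Slicing $\delta_\Theta$ with the
functional $x\mapsto\is{\xi_0}{x1_e}$ extends $j$ to a normal completely bounded
map $E_\Theta\to D_1$. In the other direction, use \eqref{iso} to identify
$V^\Theta$ with the closure of $\cA_1$ in $H$. Restricting an operator
$a\in D_1$ to $\ell^2(\Lambda)\subset H$ then gives a normal completely bounded
map $D_1\to E_\Theta$. The two maps are mutually inverse on weakly dense
subspaces, hence everywhere.

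By \eqref{j} and \eqref{cot}, the map $j\tens\id$ therefore carries $F(\Theta)$
onto $\gamma(N_1)$ and turns $F(\mu)$ into the product of $N_1$. By
\eqref{iso} it turns the scalar product of $F(\Theta)$ into a multiple of
$E(a^*a')$, where $E\colon N_1\to N$ is the conditional expectation induced by
compressing $D_1$ to $\ell^2(\Lambda)$. So the algebra of the inclusion
$N\subset N_1$ is $F(\Theta)$. Since $F$ is fully faithful, the standard
invariant of this inclusion is $(\cC,\Theta)$.
\qed

\noindent{\bf Proof of Proposition \ref{Kac}.} Let $(V,U)$ be a simple object.
The antipode of $G$ is a $*$-antiautomorphism, so the matrix
$\bigl(U_{\zeta\eta}^*\bigr)$ is a unitary representation. It makes the
conjugate space, graded by $\overline{V}(l,k)=\overline{V(k,l)}$, an
equivariant bimodule. Define
\[
R\,1_l=\sum_{\sfr(\xi)=l}\overline{\xi}\tens\xi,\qquad
\overline{R}\,1_k=\sum_{\sfl(\xi)=k}\xi\tens\overline{\xi}.
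\]
Cutting the unitarity relations of the two matrices by the projections $p_s$
and using \eqref{supp}, we get
\[
\sum_{\sfr(\eta)=l}U_{\zeta\eta}^*U_{\zeta'\eta}
=\is{\zeta'}{\zeta}p_{\sfr(\zeta)^{-1}l},\qquad
\sum_{\sfl(\eta)=k}U_{\zeta\eta}U_{\zeta'\eta}^*
=\is{\zeta}{\zeta'}p_{\sfl(\zeta)^{-1}k}.
\]
These identities say that $R$ and $\overline{R}$ are intertwiners on finitely
supported vectors. In particular the unitary of $\overline{V}\tens V$ maps
$R1_l\tens a$ to $R1_{ls^{-1}}\tens a$ for $a\in p_sH$. Hence
$\|R1_l\|^2=\dim V(\cdot,l)$ is a constant $c$. In the same way
$\|\overline{R}1_k\|^2=\dim V(k,\cdot)$ is a constant $c'$. So $R$ and
$\overline{R}$ are morphisms, and they clearly solve the conjugate equations.
Since $V$ is simple, $d(V)^2=\|R\|^2\|\overline{R}\|^2=cc'$.
\qed

We close with some special cases. Irreducible subfactors exist for every index
in
\[
\{4\cos^2(\pi/n):n\geq3\}\cup[4,\infty[
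\]
(see \cite{Jones,Popa}). By Statement \ref{s6} of Theorem \ref{main}, each of
these numbers equals $|\is{f}{g}|^{-2}$ for a pair of pre-subgroups of a
modular multiplicative unitary. So the Lagrange theorem of \cite{BBS} does not
extend to infinite dimensions, even for amenable and coamenable quantum groups.

The smallest non-integer index, $\varphi^2$ with $\varphi=(1+\sqrt5)/2$, comes
from the Fibonacci category. Here $S$ has two elements, of dimensions $1$ and
$\varphi$, and the eigenvalues of $Q$ and $\Qhat$ in \eqref{Q} are powers of
$\sqrt{\varphi}$. The Haagerup subfactor \cite{AH} gives a quantum group with a
pair of pre-subgroups of index $(5+\sqrt{13})/2$. By Proposition \ref{Kac},
neither category can be realized in this way by a Kac algebra.

The construction takes the category as its input, so it does not produce new
standard invariants. We also make no claim that the factor $P$ in Corollary
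\ref{sub} can be chosen injective. That would realize every irreducible
standard invariant inside an injective factor, a question we leave open.

\end{document}
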